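\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\def\head#1{\vspace{2mm}\noindent{\bf #1.}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\la{\lambda}
\def\si{\sigma}
\def\oh{{\hat 0}}
\def\one{{\mathbf 1}}
\def\cl#1{\langle #1\rangle}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Rind{\operatorname{Rind}}
\def\sgn{\operatorname{sgn}}
\def\ch{\operatorname{ch}}
\def\ds{\operatorname{ds}}

\begin{document}

\title[Borel--Weil--Bott for $Q(n)$]{Cohomology of flag supervarieties via oriented cup diagrams: the queer supergroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the composition factors of every cohomology group of every irreducible homogeneous vector bundle on the flag supervariety of the complex queer supergroup $Q(n)$. No dominance, regularity or typicality is assumed. The Poincar\'e polynomial of each multiplicity is a sum over the orientations of a cup diagram, and it factorises over the arcs of that diagram. We deduce the composition factors of all Weyl modules, the exact range of validity of Kempf's vanishing theorem, and the list of acyclic bundles.
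\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By the Borel--Weil--Bott theorem, a line bundle on a flag variety has cohomology in at most one degree, and that cohomology is irreducible. Both assertions fail for supergroups. The problem of finding their replacement was posed by Manin in 1981; see \cite{Sa} for its history and \cite{Co,GS1} for the basic classical supergroups. This article concerns the queer supergroup $G=Q(n)$. It has a single flag supervariety $G/B$, on which the irreducible homogeneous bundles are indexed by weights $\la\in\Z^n$. Write $H^i(\la)$ for their cohomology groups, and $L(\mu)$ for the irreducible $G$-module of highest weight $\mu$. We compute all the multiplicities $[H^i(\la):L(\mu)]$.

Penkov \cite{P1,P2} showed that the classical theorem survives for typical weights. Weights far from the walls of the Weyl chambers were treated by Penkov and Serganova \cite{PS1} and by Galban and Nakano \cite{GaN}. The structure sheaf was treated in \cite{GGNW}, see also \cite{SS}, and there are calculations for $Q(3)$ in \cite{GrS}. Penkov and Serganova \cite{PS2} used cohomology on partial flag supervarieties to give an algorithm for the irreducible characters. Brundan \cite{B1} then found a closed formula for the multiplicities in \emph{Euler characteristics}. To our knowledge, the individual groups $H^i(\la)$ have remained unknown in general, even for $i=0$. The survey \cite{GN} describes recent work.

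Our starting point is an idea of Brundan and Stroppel \cite{BS}. They regard a weight as a way of orienting a cup diagram, and show that a graded decomposition number of their cover of Khovanov's arc algebra is $q$ to the degree of the resulting oriented diagram. We extend this idea in two ways. A weight which need not be dominant prescribes only \emph{part} of an orientation, and we sum over the rest. Also each arc contributes to the degree an amount, its \emph{height}, which depends on the weight. The resulting degree is the cohomological one.

The main result is Theorem~\ref{main}. It determines the class of every $H^i(\la)$ in the Grothendieck group, hence its character. We do not determine the extensions between the composition factors. In \S\ref{sfurther} we deduce the following.
\begin{itemize}
\item All $H^i(\la)$ vanish if and only if $\la$ has two equal entries $a\neq0$ with no entry $-a$ between them.
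\item Every non-zero composition multiplicity of $H^0(\la)$, the dual of a Weyl module, is an explicit power of $2$.
\item For dominant $\la$, the higher cohomology vanishes if and only if $\la$ has at most one zero entry and, whenever $x>0$ and $-x$ are both entries, fewer than $x$ entries lie strictly between $-x$ and $x$.
\end{itemize}
We also treat all products of Schur functors of the tautological subquotient bundles and their duals, one for each subquotient, on partial flag supervarieties.

\vspace{2mm}
A small example shows how the rule works. Take $\la=(1,-1,1,-1)$ and $\mu=(1,0,0,-1)$. The diagram of $\mu$ is drawn on the vertices $1,2,\dots$, with a wall at $0$. It has a cup for the pair $\pm1$ and a half-cup for each zero:
$$
\begin{picture}(120,42)
\put(0,0){\line(0,1){40}}
\put(0,30){\line(1,0){115}}
\put(34.5,30){\oval(23,23)[b]}
\put(0,30){\oval(138,40)[br]}
\put(0,30){\oval(184,56)[br]}
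\put(20.2,30.1){$\scriptstyle\vee$}
\end{picture}
$$
The weight $\la$ labels vertex $1$ by $\vee$, because the first of its entries $\pm1$ is positive. It leaves the other vertices empty. So the cup must be anti-clockwise, while the half-cups may be oriented either way. The heights of the three arcs, defined in \eqref{height} below, are $1,1,0$. Theorem~\ref{main} gives
$$
\sum_i q^{2i}[H^i(\la):L(\mu)]=q^4\cdot q^{-1}\cdot(q+q^{-1})\cdot(1+1)=2q^2+2q^4 .
$$
The only other composition factor for this $\la$ is the trivial module, which occurs twice in each of the degrees $1,2,3,4$. Here are some of the polynomials $\sum_i t^i[H^i(\la):L(\mu)]$ for $Q(3)$:
$$
\begin{array}{c|ccc}
\la\ \backslash\ \mu&(0,0,0)&(1,0,-1)&(2,0,-2)\\\hline
(0,0,0)&1+2t+2t^2+t^3&0&0\\
(1,0,-1)&1+t&1&0\\
(2,0,-2)&2&1&1\\
(-1,0,1)&t^2+t^3&t^3&0
\end{array}
$$

The proof removes arcs one at a time with translation functors. For Euler characteristics this is the method of \cite{B1} and \cite{GS2}, and Brundan's theorem is one of our inputs. We also use Demazure's reduction to rank one \cite{De}, as adapted by Penkov. The new difficulty is that an arc with two possible orientations produces two terms which may cancel in the Euler characteristic. We have to show that they do not cancel in the derived category. To do this we identify certain induced complexes with Koszul objects, in the sense of \cite{BIK}, for the cohomology ring of $G$.

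\vspace{1mm}\noindent
{\em Notation.} We work over $\C$. Modules are finite dimensional rational supermodules, and multiplicities ignore the parity change $\Pi$. We put $t=q^2$, $(k)=1+t+\dots+t^{k-1}$ and $(k)!=(1)(2)\cdots(k)$.

\section{Diagrams}\label{sdiag}

This section sets up the combinatorics and recalls Brundan's theorem in that language.

\head{Words}
A \emph{letter} is an integer or the extra symbol $\oh$, whose numerical value is $0$. A \emph{word} is a sequence $w=(w_1,\dots,w_n)$ of letters, and a \emph{weight} is a word without $\oh$. Let $\ell(w)$ be the number of letters of non-zero value, and $z(w)$ the number of letters $0$, not counting $\oh$. Put
$$
d(w)=\sum_{p<r}\bigl(1-\sgn(w_p-w_r)\bigr).
$$
We call the positive integers \emph{vertices} and $0$ the \emph{wall}. For $x\ge0$, let $n_x$ be the number of letters of absolute value $x$. The \emph{subword} at a vertex $x$ is the sequence of signs of the letters $\pm x$, and the \emph{charge} at $x$ is the sum of these signs.

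The word $w$ is \emph{alternating} if the subword at each vertex alternates. In that case a vertex $x$ is of one of three kinds.
\begin{itemize}
\item If $n_x$ is odd then $x$ is a \emph{core vertex}. Its charge is $\pm1$.
\item If $n_x>0$ is even then $x$ is \emph{labelled}. Its label is $\vee$ if the subword begins with $+$, and $\wedge$ otherwise.
\item If $n_x=0$ then $x$ is \emph{empty}.
\end{itemize}
The \emph{core} of $w$ is the set of core vertices together with their charges.

\head{Cup diagrams}
An \emph{arc} is a pair $(i,j)$ with $0\le i<j$. It is a \emph{cup} if $i>0$ and a \emph{half-cup} if $i=0$. A \emph{cup diagram} consists of a core and a finite set of arcs, subject to the following conditions.
\begin{itemize}
\item No core vertex is an end of an arc, and no vertex is an end of two arcs.
\item There are no arcs $(i,j),(i',j')$ with $i<i'<j<j'$.
\item A vertex between the ends of an arc is a core vertex or an end of an arc.
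\end{itemize}
Its \emph{rank} is the number of vertices that are core vertices or ends of arcs. Given a core, an arc is \emph{short} if its ends are not core vertices but all vertices between them are. Every cup of a diagram is short or encloses a short cup. So a diagram with any arcs has a short one.

A weight $\mu$ is \emph{dominant} if $\mu_1\ge\dots\ge\mu_n$ and only the entry $0$ is repeated. Then $\mu$ is alternating and all its labels are $\vee$. Working from right to left, join each $\vee$ to the nearest unused empty vertex on its right. Then join the first $z(\mu)$ unused empty vertices to the wall. The result is a cup diagram $\underline\mu$, and $\mu\mapsto\underline\mu$ is a bijection from dominant weights to cup diagrams of rank $n$. The cups are those of \cite[\S2]{BS}. Similar diagrams for $Q(n)$ appear in \cite{SZ,GoS}.

\head{Orientations and heights}
Let $w$ be alternating. Put $h_w(0)=0$, and for a vertex $x$ outside the core put
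\begin{equation}\label{height}
h_w(x)=n_0+n_1+\dots+n_{x-1}+\tfrac12n_x-x .
\end{equation}
Let $c=(i,j)$ be an arc with no end in the core. Its \emph{height} is $h_w(c)=h_w(j)-h_w(i)$. The \emph{clockwise} orientation of $c$ puts $\wedge$ at $i$ and $\vee$ at $j$, and the \emph{anti-clockwise} one does the opposite. An orientation is \emph{allowed} if it agrees with $w$ at each labelled end of $c$. The wall is never labelled.

Give the clockwise orientation degree $h_w(c)$ and the other one degree $-h_w(c)$. Define $f_c(w)=0$ if $h_w(c)<0$. Otherwise let $f_c(w)$ be the sum of $q^{\deg}$ over the allowed orientations. Explicitly, if $h=h_w(c)\ge0$ then
\begin{equation}\label{fc}
f_c(w)=\begin{cases}
q^h+q^{-h}&\text{if neither end is labelled,}\\
q^{h}&\text{if only the clockwise orientation is allowed,}\\
q^{-h}&\text{if only the anti-clockwise orientation is allowed,}\\
0&\text{if the two ends have the same label.}
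\end{cases}
\end{equation}
A short arc with a labelled end always has non-negative height.

\head{Euler characteristics}
Let $B\subset G=Q(n)$ be the lower triangular Borel subgroup, $H=Q(1)^n$ its Cartan subgroup, and $V$ the natural module. Up to parity there is one irreducible $H$-module $u(\la)$ of each weight $\la$. Its dimension is $2^{\lfloor(\ell(\la)+1)/2\rfloor}$. We set $H^i(\la)=R^i\operatorname{ind}_B^Gu(\la)$. The module $H^0(\la)$ is non-zero exactly when $\la$ is dominant, and then its socle is $L(\la)$. Both $u(\la)$ and $L(\la)$ have an odd automorphism if and only if $\ell(\la)$ is odd. See \cite{P1,B1} for these facts.

For dominant $\la$, let $P_\la\supseteq B$ be the parabolic subgroup whose Levi factor has a block $Q(z(\la))$ at the zero entries and blocks $Q(1)$ elsewhere. The classes
$$
E(\la)=\sum_i(-1)^i[R^i\operatorname{ind}_{P_\la}^Gu(\la)]
$$
form a basis of the Grothendieck group of $G$-modules. By \cite{PS2,B1},
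\begin{equation}\label{schur}
\ch E(\la)=2^{\lfloor(\ell(\la)+1)/2\rfloor}\sum_{\pi\in S_n/S_\la}\pi\Bigl(x^\la\prod_{\la_p>\la_r}\frac{x_p+x_r}{x_p-x_r}\Bigr),
\end{equation}
where $S_\la$ is the stabiliser of $\la$. Call a half-cup of a diagram \emph{active} if an odd number of half-cups end to its right. The Main Theorem of \cite{B1} reads as follows.

\begin{Theorem}[Brundan]\label{brundan}
Let $\la,\mu$ be dominant. Suppose that they have the same core, and that the set of vertices labelled in $\la$ consists of one end of each cup of $\underline\mu$ together with the ends of $s\ge0$ active half-cups. Then $[E(\la):L(\mu)]=2^s$. In all other cases $[E(\la):L(\mu)]=0$.
\end{Theorem}

\section{Induced complexes}\label{sind}

We now attach a complex to each word and establish some first identities between these complexes.

\head{Induction products}
Let $D_n$ be the bounded derived category of $Q(n)$-modules. It is a Krull--Schmidt category. We write $\Hom^*$ for morphisms of all degrees and both parities, and suppress $\Pi$ from the notation. Take the split Grothendieck group of $D_n$ modulo $[\Pi X]=[X]$. It is a free $\Z[t^{\pm1}]$-module with $t[X]=[X[-1]]$, and we let $\mathcal K_n$ be its extension of scalars to $\mathbb Q(q)$. We write $X\approx Y$ for equality in $\mathcal K_n$. The multiplicity
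$$
m_\mu(X)=\sum_it^i[H^i(X):L(\mu)]
$$
is a linear function on $\mathcal K_n$. For an irreducible module $L$, call $X$ \emph{$L$-isotypic} if $L$ is the only composition factor of its cohomology. Looking at the lowest cohomology of a cone gives:
\begin{equation}\label{detect}
\text{$\Hom^*(L,-)$ detects isomorphisms between $L$-isotypic complexes.}
\end{equation}

For a parabolic subgroup $P\supseteq B$, derived induction $\Rind_P^G$ is right adjoint to restriction, is transitive, and satisfies the tensor identity. We also need the following standard facts; see \cite{P2,B1,B2}.
\begin{itemize}
\item[(I1)] The bundle induced from a $P$-module $U$ has a $GL_n$-equivariant filtration. Its factors are the bundles $\mathcal U\otimes\Omega^p$ ($p\geq0$) on the underlying partial flag variety, where $\mathcal U$ is the ordinary bundle with fibre $U$.
\item[(I2)] Serre duality: $(\Rind_B^GU)^*\approx\Rind_B^G(U^*)[\binom n2]$.
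\item[(I3)] Two weights have the same central character if and only if they have the same charge at every vertex \cite{Se}. So $D_n$ decomposes according to charge. Charges add under parabolic induction.
\end{itemize}

For $X\in D_m$ and $Y\in D_n$, let $X\circ Y\in D_{m+n}$ be the complex parabolically induced from $X\boxtimes Y$. For an integer $a$, let $U(a)$ be the $Q(1)$-module $u(a)$. Let $U(\oh)$ be the two dimensional projective cover of $U(0)=\C$. Thus $U(a)$ is projective and injective for every letter other than $0$. Define
$$
R(w)=U(w_1)\circ\dots\circ U(w_n),\qquad
\cl w=2^{-\lfloor\ell(w)/2\rfloor}q^{-d(w)}\gamma_{z(w)}^{-1}\,[R(w)]\in\mathcal K_n,
$$
where
\begin{equation}\label{gamma}
\gamma_z=\prod_{k=1}^z\frac{1+t+\dots+t^{k-1}}{1+t^{k-1}} .
\end{equation}
For a weight $\la$, the outer product of the $U(\la_p)$ is a sum of $2^{\lfloor\ell(\la)/2\rfloor}$ copies of $u(\la)$. Hence
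\begin{equation}\label{norm}
[\Rind_B^Gu(\la)]=q^{d(\la)}\gamma_{z(\la)}\cl\la .
\end{equation}

\head{Koszul objects}
By \cite{BKN}, the ring $H^*(G,\C)$ is the ring of $GL_n$-invariant polynomial functions on $\mathfrak g_{\bar1}=\mathfrak{gl}_n$, and restriction in cohomology is restriction of functions. So
$$
H^*(G,\C)=\C[e_1,\dots,e_n],
$$
where $e_i$ has degree $i$ and is the $i$th elementary symmetric function of the eigenvalues. Put $e_i=0$ for $i>n$. Define $K_i\in D_n$ by the triangle
$$
\C\longrightarrow K_i\longrightarrow\C[1-i]\xrightarrow{\ e_i\ }\C[1],
$$
and let $K_I=\bigotimes_{i\in I}K_i$. There are natural maps $\iota:X\to X\otimes K_I$, and $m_\mu(X\otimes K_i)=(1+t^{i-1})m_\mu(X)$.

The Hochschild--Serre spectral sequence for the unipotent radical, together with a comparison of weights, gives two further facts.
\begin{itemize}
\item[(I4)] For a module of weight zero over the Levi factor of $P$, inflation to $P$ is an isomorphism on cohomology.
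\item[(I5)] If $U$ is an injective $H$-module of weight $\la$ and $M$ is a $B$-module, then $\Ext_B^i(M,U)=\Hom_H(H_i(\mathfrak n,M),U)$, where $\mathfrak n$ is the nilradical of $\operatorname{Lie}B$. This vanishes for $i\gg0$. It vanishes for all $i>0$ if every weight of $M$ is $\le\la$.
\end{itemize}

\begin{Lemma}\label{koszul}
{\rm(i)} If $z(w)=0$, every morphism $X\to R(w)$ extends along $\iota$ to $X\otimes K_I$. The same holds for shifts and direct summands of $R(w)$.

{\rm(ii)} If $a$ is a letter other than $0$, then $(U(a)\circ X)\otimes K_i\cong U(a)\circ(X\otimes K_i)$. The same holds with $U(a)$ on the right.
\end{Lemma}

\begin{proof}
(i) Write $R(w)=\Rind_B^GU$. By (I5), $\Ext_B^{>0}(U,U)=0$. By the tensor identity, each $e_i$ therefore acts as zero on $R(w)$. So $\iota:R(w)\to R(w)\otimes K_I$ has a retraction. Compose it with $X\otimes K_I\to R(w)\otimes K_I$.

(ii) By (I4), the restriction of $e_i$ to the parabolic subgroup is inflated from the Levi factor $Q(1)\times Q(n-1)$. Positive degree classes of $Q(1)$ kill the projective module $U(a)$. So $e_i$ acts on $U(a)\boxtimes X$ as $1\boxtimes e_i$. Now take cones and induce.
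\end{proof}

Write $\one_k$ for the trivial $Q(k)$-module.

\begin{Lemma}\label{zeros}
The following hold in $D_k$.
\begin{itemize}
\item[(i)] $U(1)\circ\one_{k-1}\cong V$.
\item[(ii)] $U(0)\circ\one_{k-1}\approx(k)\one_k$, and $U(\oh)\circ\one_{k-1}\approx K_k\approx\one_{k-1}\circ U(\oh)$.
\item[(iii)] $R(\oh^{\,k-a}0^a)\approx(a)!\,K_{a+1}\otimes\dots\otimes K_k$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) On $\mathbb P^{k-1}$ the bundles $\Omega^p(1)$ are acyclic for $p>0$. By (I1) the left hand side is a module of dimension $2k$. It contains $V$ by adjunction.

(ii) The group $GL_k$ acts trivially on $H^*(\mathbb P^{k-1},\Omega^p)$, so these complexes are $\C$-isotypic by (I1). By (I4),
$$
\Hom^*(\C,U(0)\circ\one_{k-1})=H^*(Q(1)\times Q(k-1),\C).
$$
This is free over $\C[e_1,\dots,e_k]$ on generators of degrees $0,\dots,k-1$, and \eqref{detect} gives the first assertion. Similarly $\Hom^*(\C,U(\oh)\circ\one_{k-1})$ is the cyclic module $\C[e_1,\dots,e_k]/(e_k)$. Its generator extends to $K_k$, and the extension is an isomorphism by \eqref{detect}. The other order is treated in the same way.

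(iii) Use (ii), Lemma~\ref{koszul}(ii) and induction on $k$.
\end{proof}

\head{Reordering letters}
Take integers $a>b$. By (I1), $\Rind_B^{Q(2)}u(a,b)$ is concentrated in degree $0$. By Theorem~\ref{brundan} it is irreducible unless $a+b=0$. By (I2),
\begin{equation}\label{ranktwo}
\Rind_B^{Q(2)}u(b,a)\approx H^0(-b,-a)^*[-1].
\end{equation}

\begin{Lemma}\label{reorder}
The class $\cl w$ depends only on the subwords at the vertices and on the numbers of letters $0$ and $\oh$. It is zero unless $w$ is alternating. If $n_0=0$ and all $n_x\le1$, then $\cl w=[L(\mu)]$, where $\mu$ is the dominant rearrangement of $w$.
\end{Lemma}

\begin{proof}
By \eqref{ranktwo}, $R(b,a)\approx tR(a,b)$ for integers $a>b$ with $a+b\ne0$. Tensoring with $K_1$ and using Lemma~\ref{koszul}(ii), we may replace a letter $0$ by $\oh$ here. Also $R(0,\oh)\approx R(\oh,0)$ by Lemma~\ref{zeros}(ii). This proves the first statement.

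For $a\neq0$ the weights $\pm(a,a)$ are not dominant, so $R(a,a)=0$ by (I2). A word which is not alternating can be reordered so that two equal non-zero letters are adjacent. This proves the second statement.

In the last case, reversing $\mu$ shifts cohomology up by $\binom n2$, the dimension of the flag variety. So $H^i(\mu)=0$ for $i>0$, and $H^0(\mu)=L(\mu)$ by Theorem~\ref{brundan}.
\end{proof}

\begin{Lemma}\label{triple}
For $a\ne0$ we have $R(a,-a,a)\ne0$. For $a=\pm1$ we have $\cl{a,-a,a}=\cl{a,\oh,\oh}$.
\end{Lemma}

\begin{proof}
By (I2) we may assume $a>0$. Let $M=H^0(a,-a)/L(a,-a)$. By Theorem~\ref{brundan}, $M=L(a-1,1-a)$ if $a>1$, while $M$ has two trivial composition factors if $a=1$. Since $R(a,a,-a)=0$, we have $U(a)\circ L(a,-a)\cong(U(a)\circ M)[-1]$. So by \eqref{ranktwo} the complex $Z=\Rind_B^Gu(a,-a,a)$ lies in a triangle
$$
(U(a)\circ M^*)[-1]\longrightarrow Z\longrightarrow(U(a)\circ M)[-2]\longrightarrow U(a)\circ M^*.
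$$
Suppose $a>1$. Then $M^*\approx M$, and $U(a)\circ M\neq0$ because $(a,a-1,1-a)$ is dominant. A non-zero bounded complex is not isomorphic to a proper shift of itself, so $Z\ne0$.

Suppose $a=1$. By Lemma~\ref{zeros}(i), $Z$ is $V$-isotypic with multiplicity $2t+2t^2$. The complex $X=R(1,\oh,\oh)\approx V\otimes K_{\{1,2\}}$ has multiplicity $2+2t$. By (I5), $\Hom^*(V,X)$ is generated by $\iota$ over the division superalgebra $\End(V)$, and $\Hom^*(V,Z)$ is finite dimensional. Choose a homogeneous basis of the latter over $\End(V)$, and extend its elements using Lemma~\ref{koszul}(i). This gives a map to $Z$ from a sum of shifts of $X$, which is an isomorphism by \eqref{detect}. Comparing multiplicities, $Z\approx tX$. Since $d(1,-1,1)=3$ and $d(1,\oh,\oh)=1$, the lemma follows.
\end{proof}

\section{Translation functors}\label{strans}

In this section we learn how to remove a short arc, apart from one case which is deferred to \S\ref{ssplit}.

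\head{Slides and caps}
Let $x,y$ be adjacent vertices and $\si=\pm1$. We also allow $(x,y,\si)=(1,0,-1)$. Define $T=T^\si_{x,y}$ on complexes of a given charge as follows. Tensor with $V$ if $\si(y-x)=1$ and with $V^*$ otherwise. Then project onto the charge obtained by subtracting $\si$ at $x$ and, if $y\neq0$, adding $\si$ at $y$. For $y\ne0$ we have $T^\si_{x,y}=T^{-\si}_{y,x}$. The functor $T$ is exact on modules and commutes with $-\otimes K_I$.

By the tensor identity and (I3), $T(X\circ Y)$ is an extension of $TX\circ Y$ and $X\circ TY$. The second of these is the subobject if we tensor with $V$, and the first if we tensor with $V^*$. Hence $TR(w)$ has a filtration with one term for each way of changing a single letter by
\begin{equation}\label{moves}
\si x\mapsto\si y\qquad\text{or}\qquad-\si y\mapsto-\si x .
\end{equation}
A tensor product with $U(\pm1)$ is projective. So a newly created zero is always $\oh$, and by dimensions each term consists of two copies of $R$ of the new word. The exception is that changing a letter $0$ gives one copy. If $v$ has no letters of absolute value $x$ or $y$, then
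\begin{equation}\label{local}
T(X\circ R(v))\cong TX\circ R(v).
\end{equation}

Let $\theta=\theta^\si_{x,y}$ be the operator $\frac12[T]$ on $\mathcal K_n$, except that $\theta=[T]$ when $y=0$ and the sum of the charges of the source is even. That sum has the parity of $\ell(w)$. So $\theta$ is normalised to absorb the powers of $2$ in the definition of $\cl w$.

Now fix a core. We call $\theta$ a \emph{slide} if $y\ne0$, exactly one of $x,y$ is a core vertex, and $\theta$ interchanges the charges at $x$ and $y$. We call $\theta$ a \emph{cap} if neither $x$ nor $y$ is a core vertex.

\begin{Lemma}\label{simples}
The following hold in the Grothendieck group of $G$-modules.
\begin{itemize}
\item[(i)] A slide sends $[L(\mu)]$ to $[L(\mu')]$, where $\underline{\mu'}$ is obtained from $\underline\mu$ by interchanging $x$ and $y$.
\item[(ii)] A cap kills $[L(\mu)]$ unless $x$ and $y$ are joined by an arc of $\underline\mu$. In that case it gives $[L(\mu')]$, where $\underline{\mu'}$ has the new core and all the other arcs of $\underline\mu$.
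\end{itemize}
Consequently $m_\mu(X)=m_{\mu'}(\theta X)$ whenever $\mu'$ is defined and $X$ has the charge of $\mu$.
\end{Lemma}

\begin{proof}
Every dominant weight with the new core is $\mu'$ for a unique $\mu$. So it suffices to show that $[\theta E(\la):L(\mu')]=[E(\la):L(\mu)]$ for all dominant $\la$ with the given core.

Suppose $y\ne0$. A move \eqref{moves} applied to $\la$ gives a dominant weight or a word with two equal adjacent non-zero letters. So a slide just interchanges $x$ and $y$ in $\la$. A cap kills $E(\la)$ unless exactly one of $x,y$ is labelled, and then it gives $E(\la')$, where $\la'$ retains all the other labels. In both cases the assertion follows from Theorem~\ref{brundan}.

Suppose $y=0$. Again let $\la'$ be the dominant weight with the new core and the labels of $\la$ at vertices $>1$. By Lemma~\ref{zeros}(i)--(ii),
$$
\theta E(\la)=\begin{cases}
(1+(-1)^{z(\la)})E(\la')&\text{if vertex $1$ is labelled,}\\
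E(\la')&\text{if vertex $1$ is empty and $z(\la)>0$,}\\
0&\text{if vertex $1$ is empty and $z(\la)=0$.}
\end{cases}
$$
We have $z(\la)\equiv z(\mu)\pmod 2$, and the half-cup $(0,1)$ is active exactly when these numbers are even. Deleting it does not affect which other half-cups are active. So Theorem~\ref{brundan} settles the first two cases. In the third case, $[E(\la):L(\mu)]\ne0$ would force $s=z(\mu)/2$. Then every active half-cup, including $(0,1)$, would have a labelled end, which is false.
\end{proof}

A \emph{reduction} along a short arc $c$ is a composite $\Theta$ of slides, each moving one end of $c$ a step towards the other, followed by a cap once the ends are adjacent. If $c$ is an arc of $\underline\mu$, Lemma~\ref{simples} gives
\begin{equation}\label{reduce}
m_\mu(X)=m_{\mu'}(\Theta X),
\end{equation}
where the arcs of $\underline{\mu'}$ are those of $\underline\mu$ other than $c$.

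\head{Moving letters}
In the next three lemmas $w$ is alternating.

\begin{Lemma}\label{oneterm}
Suppose $x$ is labelled, and let $\tau$ be the first sign of its subword. Exactly one end of this subword has sign $\si$. Let $w'$ be obtained by moving that letter to the same end of the subword at $y$, or by turning it into $\oh$ if $y=0$. Then
$$
\theta^\si_{x,y}\cl w=q^{\tau(x-y)(n_x/2-1+\beta)}\cl{w'},
$$
where $\beta$ is the number of letters of $w$ of value $\si y$.
\end{Lemma}

\begin{proof}
Suppose $\si=\tau$. Reorder $w$ so that the first letter $\si x$ comes before all letters of absolute value $y$, and these come before the remaining letters $\pm x$. Changing a letter $-\si y$ produces two consecutive signs $-\si$ at $x$. So does changing any letter $\si x$ other than the first. By Lemma~\ref{reorder}, the only non-zero term of $TR(w)$ is the one for $w'$. Hence $\theta\cl w=q^{d(w')-d(w)}\cl{w'}$.

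The only letters contributing to $d(w')-d(w)$ are the other $n_x/2-1+\beta$ letters of value $\si x$ or $\si y$. Each contributes $\tau(x-y)$. If $\si=-\tau$, use the mirror image of this ordering.
\end{proof}

\begin{Lemma}\label{pairs}
Let $x$ be a core vertex with $n_x\ge3$. Then $\cl w$ is unchanged if we shorten the subword at $x$ by two and lengthen the subword at an adjacent core vertex $y$ by two, keeping the core fixed. If $x=1$, we may instead add two letters $\oh$.
\end{Lemma}

\begin{proof}
We first show that for all signs $\si,\tau$,
\begin{equation}\label{four}
\cl{\si x,-\si x,\si x,\tau y}=\cl{\si x,\tau y,-\tau y,\tau y}.
\end{equation}
If $\tau=-\si$, apply $\theta^{-\si}_{x,y}=\theta^\si_{y,x}$ to $\cl{-\si x,\si x,\si y,-\si y}$. Lemma~\ref{oneterm} can be used at $x$ or at $y$. The two answers are $q^{\si(y-x)}$ times the two sides of \eqref{four}.

If $\tau=\si$, then \eqref{four} is symmetric in $x$ and $y$, so we may assume $y=x+\si$. Apply $T^\si_{x,y}$ to $R(\si x,-\si y,\si x,\si y)=0$. Changing the third letter gives a word which is not alternating. The remaining terms come from
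$$
v=(\si x,-\si x,\si x,\si y)\quad\text{and}\quad v'=(\si y,-\si y,\si x,\si y),
$$
with $v$ giving the subobject. Hence $R(v)\approx tR(v')$. As $d(v)-d(v')=2$, this is \eqref{four}.

In general, reorder $w$ so that \eqref{four} or Lemma~\ref{triple} applies to consecutive letters, with the other letters $\pm x$ on their left and the other letters of absolute value $y$ on their right. Here $y=0$ in the second case. The substitution replaces a pair of values $\pm x$ by $\pm y$. On each side, the other letters of absolute value $x$ or $y$ form a multiset stable under negation. So the contribution to $d$ of the letters outside the substitution does not change.
\end{proof}

\begin{Lemma}\label{wall}
Suppose vertex $1$ is empty, and put $k=n_0$. If $k=0$ then $\theta^{-1}_{1,0}\cl w=0$. Otherwise
$$
\theta^{-1}_{1,0}\cl w=(q^{k-1}+q^{1-k})\cl{w'},
$$
where $w'$ is obtained by changing a letter $\oh$ to $1$, or a letter $0$ if there is no $\oh$.
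\end{Lemma}

\begin{proof}
The case $k=0$ is clear. Otherwise we may assume by \eqref{local} that $w=\oh^{\,k-a}0^a$ and that $w'$ begins with $1$. By Lemmas~\ref{zeros} and~\ref{koszul}(ii),
$$
V\otimes R(w)\approx(a)!\;U(1)\circ(K_{a+1}\otimes\dots\otimes K_k),
$$
where the Koszul objects now belong to $D_{k-1}$. There $e_k=0$, so $K_k\approx(1+t^{k-1})\one_{k-1}$. Hence the right hand side is $(1+t^{k-1})R(w')$ if $a<k$, and $(k)R(w')$ if $a=k$. Finally use $d(w)-d(w')=k-1$ and \eqref{gamma}.
\end{proof}

\head{Removing short arcs}
Let $w$ be alternating and let $c=(i,j)$ be a short arc for its core. Say that $c$ is \emph{removable} if some reduction $\Theta$ along $c$ satisfies
\begin{equation}\label{removable}
\Theta\cl w=f_c(w)\cl{w'},
\end{equation}
where $w'$ is alternating and, up to reordering as in Lemma~\ref{reorder}, differs from $w$ only in the letters with absolute value in $[i,j]$.

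\begin{Lemma}\label{easy}
A short arc is removable unless it is a cup of non-negative height with both ends empty.
\end{Lemma}

\begin{proof}
{\em Case one: $c$ has a labelled end $x$.}
Let $\tau$ be the first sign at $x$. Slide $x$ towards the other end using Lemma~\ref{oneterm}, taking $\si$ opposite to the charge of the next core vertex $y$. The resulting word $v$ is alternating and has the same label at $y$ as $w$ had at $x$. Here $\beta=(n_y-1)/2$, so by \eqref{height} the exponent of $q$ is $\tau(h_w(x)-h_v(y))$. The value of $h$ at the other end is unchanged. This reduces us to the case that the other end $y$ is adjacent to $x$.

Apply Lemma~\ref{oneterm} once more, for a cap. Now $\beta=n_y/2$, or $\beta=n_0$ if $y=0$. So the exponent is $\tau(h_w(x)-h_w(y))$, which is the degree of the orientation prescribed at $x$. The new word is alternating unless $y$ has the same label as $x$, and then the result is zero. This agrees with \eqref{fc}.

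{\em Case two: $c=(0,j)$ with $j$ empty.}
By Lemma~\ref{pairs} we may assume that $n_x=1$ for $0<x<j$. Then $h_w(c)=n_0-1$. Sliding an empty vertex past a single letter gives just one term and does not change $d$. So we may assume $j=1$, and Lemma~\ref{wall} applies.

{\em Case three: $c$ is a cup of negative height.}
Both ends are empty, and $n_x=1$ between them. Slide the ends together. The cap then gives zero, since there is no letter to change.
\end{proof}

\section{Cups with empty ends}\label{ssplit}

For the remaining cups, reduction gives two terms, and we must prove that the extension between them splits. We do this for a special class of words, whose complexes we determine along the way.

\head{Special words}
An alternating word $s$ is \emph{special of depth $k$} if $n_0=0$, some vertex $y$ has $n_y=2k+1$, and $n_x\le1$ for all other vertices. Call it \emph{enclosed} if $k\ge1$ and there is an empty vertex to the left of $y$.

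Let $s$ be enclosed, let $\si$ be the charge at $y$, and let $c$ be the short cup around $y$. Its height is $2k-1$. Define a reduction $\Theta$ along $c$ by sliding the ends past single letters to $y\pm1$, then applying $\theta^\si_{y,y+1}$, and then $\theta^{-\si}_{y,y-1}$. Let $F$ be the corresponding composite of functors.

Under $T^\si_{y,y+1}$ only the first and last letters at $y$ give non-zero terms. The cap turns each of these into a single term by Lemma~\ref{oneterm}. The two resulting words are
$$
(\si(y+1),-\si(y-1),\si y,\dots,\si y)\quad\text{and}\quad(\si y,\dots,\si y,-\si(y-1),\si(y+1)),
$$
followed by the other single letters. Both are reorderings of one special word $s'$ of depth $k-1$. Their values of $d$ differ from that of the word before these two steps by $-\si(2k-1)$ and $\si(2k-1)$, respectively. For either sign $\si$, the larger value belongs to the subobject. So there is a triangle
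\begin{equation}\label{triangle}
X_2\longrightarrow FR(s)\longrightarrow X_1\longrightarrow X_2[1],\qquad X_2\approx X_1[1-2k],
\end{equation}
in which $X_1$ is a sum of copies of a single shift of $R(s')$. If it splits, then
\begin{equation}\label{split}
\Theta\cl s=(q^{2k-1}+q^{1-2k})\cl{s'}.
\end{equation}

\begin{Lemma}\label{isotypic}
If $s$ is special of depth $k$, then $R(s)$ is $L(\mu)$-isotypic for some $\mu$ whose arcs are totally ordered by nesting. If $s$ is not enclosed, then $\underline\mu$ has $2k$ half-cups and no cups.
\end{Lemma}

\begin{proof}
Use induction on $k$, the case $k=0$ being Lemma~\ref{reorder}. Suppose $m_\mu\cl s\ne0$. A short arc not enclosing $y$ has height $-1$. By Lemma~\ref{easy} and \eqref{reduce}, the only short arc of $\underline\mu$ is therefore the one around $y$. If $s$ is not enclosed, this is a half-cup, so $\underline\mu$ has no cups and is determined by its rank. If $s$ is enclosed, then $m_{\mu'}\cl{s'}\ne0$ by \eqref{reduce} and \eqref{triangle}. By induction this determines $\mu'$, hence $\mu$, and every arc encloses $y$.
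\end{proof}

\head{Detecting a cohomology class}
The next argument tests cohomology on a single odd element, as in the theory of rank varieties \cite{BKN}. The specialisation of characters which appears in it is the Grothendieck group version of a Duflo--Serganova functor. Computing such a functor by commuting it with translation functors is a technique from \cite{HW}; see also \cite{GoS}.

\begin{Lemma}\label{nonzero}
Let $L=L(\mu)$ be as in Lemma~\ref{isotypic}, with $k\ge1$, and let $I\subseteq\{1,\dots,2k-1\}$. Then $e_{2k}\iota:L\to L\otimes K_I[2k]$ is non-zero.
\end{Lemma}

\begin{proof}
Let $\ds$ denote the specialisation of two variables of a character to $1$ and $-1$. By \eqref{schur}, $\ds E(\la)=0$ if $z(\la)<2$. Otherwise $\ds E(\la)$ is the Euler characteristic for $Q(n-2)$ of the weight $\la$ with two zeros deleted. So $\ds$ is a homomorphism of Grothendieck rings which preserves charge, $V$ and $V^*$. It therefore commutes with all the operators $\theta$.

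We claim that $\ds^k[L]\ne0$. First let $k=1$. The dominant weights with the core of $\mu$ are $\la_0$, which has two zeros, and $\la_r$ for $r\geq 1$, which labels the $r$th vertex outside the core. Theorem~\ref{brundan} gives
$$
E(\la_0)=[L(\la_0)],\quad E(\la_1)=[L(\la_1)]+2[L(\la_0)],\quad E(\la_r)=[L(\la_r)]+[L(\la_{r-1})]
$$
for $r\ge2$. Hence $\ds[L(\la_0)]\ne0$ and $\ds[L(\la_r)]=2(-1)^r\ds[L(\la_0)]$ for $r\ge1$.

Now let $k$ be arbitrary. Let $\nu$ be a dominant weight for $Q(n-2)$ with the same core as $\mu$, and let $\Theta_\nu$ be a composite of reductions removing all the arcs of $\underline\nu$. By \eqref{reduce}, $L(\nu)$ has non-zero coefficient in $\ds[L]$ if and only if $\ds\Theta_\nu[L]\ne0$. By Lemma~\ref{simples}, $\Theta_\nu[L]=0$ unless every arc of $\underline\nu$ is an arc of $\underline\mu$. In that case $\Theta_\nu[L]$ is an irreducible class of the kind just treated, so $\ds$ does not kill it. The arcs of $\underline\mu$ are nested and the number of half-cups is even. So exactly one $\nu$ qualifies: delete the two outermost half-cups, or the outermost cup if there are no half-cups. Thus $\ds[L]$ is a non-zero multiple of $[L(\nu)]$, and $\underline\nu$ again has these two properties. The claim follows by induction.

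Let $v\in\mathfrak g_{\bar1}=\mathfrak{gl}_n$ permute the first $2k$ basis vectors cyclically and kill the others. Then $e_i(v)=0$ for $i<2k$ and $e_{2k}(v)\neq0$. The even element $v^2=\frac12[v,v]$ is semisimple. Restrict to the category of modules over $\C v\oplus\C v^2$ which are semisimple over $v^2$. Its indecomposable objects are trivial or projective, and its cohomology ring is $\C[\eta]$ with $\eta$ of degree $1$. The class $e_i$ restricts to $e_i(v)\eta^i$. So $\iota$ becomes split injective, and it suffices to show that $L$ does not become projective.

The torus element $g=\operatorname{diag}(1,-1,\dots,1,-1,x_{2k+1},\dots,x_n)$ anticommutes with $v$. So it has trace zero on each non-zero eigenspace of $v^2$ in $L$. If $L$ were projective, then $\ker v=\operatorname{im}v$ on the zero eigenspace, and the trace would vanish there too. But the trace of $g$ on $L$ is the character of $\ds^k[L]$, which is not identically zero.
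\end{proof}

\head{Socles}
We need two facts about self-extensions. Compare \cite{GrS} for the first.

\begin{Lemma}\label{socle}
{\rm(i)} Let $M$ be an $L(\mu)$-isotypic module. If $z(\mu)=0$ then $M$ is semisimple. In general, the length of $M$ is at most twice that of its socle.

{\rm(ii)} The functor $T$ underlying a slide, or a cap with $y\neq0$, takes semisimple modules to semisimple modules.
\end{Lemma}

\begin{proof}
(i) The length of $M$ is that of the $H$-module $M_\mu$, and an irreducible $H$-submodule of $M_\mu$ generates an irreducible submodule of $M$. So it suffices to prove the statements for $M_\mu$. The odd Cartan elements $\bar h_p$ act on it as anticommuting operators with $\bar h_p^2=\mu_p$. Those with $\mu_p\neq0$ generate a semisimple Clifford algebra. If $\mu_p=\mu_{p+1}=0$, then $\bar h_p-\bar h_{p+1}$ acts as zero. Indeed, it is a bracket of root vectors for $\pm(\varepsilon_p-\varepsilon_{p+1})$, and neither of $\mu\pm(\varepsilon_p-\varepsilon_{p+1})$ is a weight of $M$. So if $z(\mu)>0$, the socle of $M_\mu$ is the kernel of a single operator of square zero.

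(ii) If $TL(\mu)\neq0$, it has two composition factors, both $L(\mu')$, and $\ell(\mu')=\ell(\mu)$. The odd automorphism of $V$ or $V^*$ gives an action on its socle of a Clifford superalgebra of rank one more than that of $\End(L(\mu))\cong\End(L(\mu'))$. This simple superalgebra is too large to act on $L(\mu')$. So the socle has length two.
\end{proof}

Call $(L,I)$ \emph{rigid} if $L\otimes K_I$ is indecomposable and $H^0(L\otimes K_I)$ has socle $L$. Let $N,N'$ be semisimple $L$-isotypic modules of equal length. For rigid $(L,I)$,
\begin{equation}\label{rigid}
\text{a morphism $N\otimes K_I\to N'\otimes K_I$ which is injective on $N$ is invertible.}
\end{equation}
Indeed, such a morphism maps $N$ isomorphically onto the socle $N'$. So we may assume $N=N'$ and that it is the identity on $N$. Its difference from the identity then has no invertible matrix entry, so lies in the radical of $\End(N\otimes K_I)$.

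\head{The splitting theorem}

\begin{Theorem}\label{splitting}
Let $s$ be special of depth $k$, and let $L=L(\mu)$ be as in Lemma~\ref{isotypic}.
\begin{itemize}
\item[(i)] Up to a shift, $R(s)\cong N\otimes K_I$, where $N$ is a semisimple $L$-isotypic module, $I\subseteq\{1,\dots,2k\}$, and $(L,I)$ is rigid. Moreover $1\in I$ if and only if $z(\mu)>0$.
\item[(ii)] If $s$ is enclosed then \eqref{split} holds.
\end{itemize}
\end{Theorem}

\begin{proof}
We use induction on $k$.

{\em Case one: $s$ is not enclosed.}
By Lemma~\ref{pairs}, $\cl s=\cl{\hat\mu}$, where $\hat\mu$ is $\mu$ with its $2k$ zeros replaced by $\oh$. Put $I=\{1,\dots,2k\}$ and $M=\Rind_{P_\mu}^Gu(\mu)$. By Lemmas~\ref{koszul}(ii) and~\ref{zeros}(iii),
$$
R(\hat\mu)\approx2^{\lfloor\ell(\mu)/2\rfloor}M\otimes K_I .
$$
The half-cups of $\underline\mu$ have heights $2k-1,\dots,1,0$. Removing them with Lemma~\ref{easy}, and using $d(\hat\mu)=\binom{2k}2$, we get $m_\mu(M\otimes K_I)=\prod_{i\in I}(1+t^{i-1})$. Hence $M\cong L$. By (I5), $\Hom^*(L,L\otimes K_I)$ has rank one over $\End(L)$. So $(L,I)$ is rigid.

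{\em Case two: $s$ is enclosed.}
Let $(L',I')$ be the rigid pair for $s'$. By Lemmas~\ref{simples} and~\ref{socle}(ii), $FL$ is a non-zero sum of copies of $L'$. So on $L$-isotypic modules $F$ is faithful, preserves semisimplicity, and multiplies lengths by a constant. Shift $Z=R(s)$ and the triangle \eqref{triangle} so that $X_1=N_1\otimes K_{I'}$, with $N_1$ a semisimple module in degree $0$. Then $Z$ has no cohomology in negative degrees. We claim that
\begin{equation}\label{bottom}
H^0(FZ)\longrightarrow H^0(X_1)\ \text{is an isomorphism.}
\end{equation}
For $k\ge2$ this holds because $X_2$ has no cohomology below degree $3$.

For $k=1$, first take $s=(a,-a,a)$. Then $X_1$ and $X_2[1]$ are modules of the same length. If the kernel of the connecting map makes up a fraction $\rho$ of that length, then $m_\mu\cl s=\rho(q+q^{-1})$ by \eqref{reduce}. By \eqref{norm} the number $\rho$ is an integer, and it is non-zero by Lemma~\ref{triple}. So $\rho=1$ and the triangle splits. Now \eqref{local} gives \eqref{split} for every enclosed word of depth $1$, and \eqref{bottom} follows by counting lengths.

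Let $N$ be the socle of $H^0(Z)$. By \eqref{bottom}, $FN$ embeds in $N_1$, and we claim that $FN=N_1$. If $z(\mu)=0$, this holds because $H^0(Z)$ is semisimple. Otherwise $1\in I'$, so $H^0(X_1)$ has exactly twice the length of $N_1$, and the claim follows from Lemma~\ref{socle}(i).

Put $I=I'\cup\{2k\}$ and $S=N\otimes K_{I'}$. Let $\varphi:N\otimes K_I\to Z$ be \emph{any} extension of the inclusion of $N$. One exists by Lemma~\ref{koszul}(i). Complete it to a morphism of triangles
$$
\begin{array}{ccccccc}
S&\longrightarrow&N\otimes K_I&\longrightarrow&S[1-2k]&\xrightarrow{\,e_{2k}\,}&S[1]\\[1mm]
\big\|&&\ \ \big\downarrow\varphi&&\ \ \big\downarrow\psi&&\big\|\\[1mm]
S&\longrightarrow&Z&\longrightarrow&C&\longrightarrow&S[1].
\end{array}
$$
The composite $FS\to FZ\to X_1$ is an isomorphism by \eqref{rigid}. So \eqref{triangle} splits, which proves (ii). It also follows that $FC\cong X_2$. In particular, $C$ has no cohomology below degree $2k-1$.

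Suppose that $H^{2k-1}(\psi)$ kills an irreducible summand $L$ of $N$. Then $\psi$ vanishes on $L[1-2k]$. The right hand square shows that $e_{2k}\iota:L\to L\otimes K_{I'}[2k]$ is zero, contradicting Lemma~\ref{nonzero}. So $\psi$ is injective on $N$, and $F\psi$ is injective on $FN$. By \eqref{rigid}, $F\psi$ is an isomorphism. Hence so are $\psi$ and $\varphi$.

Thus $Z\cong N\otimes K_I$, and $H^0(L\otimes K_I)$ has socle $L$ by the definition of $N$. If $L\otimes K_I$ were decomposable, there would be a non-invertible idempotent endomorphism of $N\otimes K_I$ fixing $\iota$. Composing it with $\varphi$ would give a non-invertible extension of the inclusion of $N$, and we have shown that there is none. So $(L,I)$ is rigid. Finally $z(\mu)=z(\mu')$, which gives the last assertion of (i).
\end{proof}

\begin{Corollary}\label{all}
Every short arc of an alternating word is removable.
\end{Corollary}

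\begin{proof}
By Lemma~\ref{easy}, we need only treat a cup $(i,j)$ with empty ends and non-negative height. The height is odd, say $2k-1$. By Lemma~\ref{pairs} we may assume that $n_{i+1}=2k+1$ and that the other vertices inside the cup carry single letters. Slide the end $j$ down to $i+2$. Now apply Theorem~\ref{splitting}(ii) to the word formed by the letters at $i+1$, and use \eqref{local}.
\end{proof}

\section{The Borel--Weil--Bott theorem}

The ingredients of the following formula are defined in \S\ref{sdiag} and in \eqref{gamma}.

\begin{Theorem}\label{main}
Let $\la\in\Z^n$ be any weight and let $\mu\in\Z^n$ be dominant. If $\la$ is alternating and has the same core as $\mu$, then
$$
\sum_{i\ge0}q^{2i}\,[H^i(\la):L(\mu)]=q^{d(\la)}\,\gamma_{z(\la)}\prod_{c}f_c(\la),
$$
where $c$ runs over the arcs of $\underline\mu$. Otherwise $L(\mu)$ is not a composition factor of any $H^i(\la)$.
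\end{Theorem}

When all heights are non-negative, the product is the sum of $q^{\deg}$ over all orientations of $\underline\mu$ which agree with the labels of $\la$.

\begin{proof}
The last assertion follows from Lemma~\ref{reorder} and (I3). By \eqref{norm}, it remains to show that
$$
m_\mu\cl w=\prod_cf_c(w)
$$
for every alternating word $w$ with the same core as $\mu$. We use induction on the number of arcs.

If there are no arcs, then there are $n$ core vertices. So $w$ is a rearrangement of $\mu$, and Lemma~\ref{reorder} applies. Otherwise choose a short arc $c=(i,j)$ of $\underline\mu$. By Corollary~\ref{all} and \eqref{reduce},
$$
m_\mu\cl w=f_c(w)\,m_{\mu'}\cl{w'}.
$$
If $f_c(w)=0$ we are done. If not, $w'$ has the core of $\mu'$, as it arises from $w$ by the moves \eqref{moves} and those of Lemma~\ref{pairs}. No other arc ends at a vertex in $[i,j]$, and $w'$ has the same number of letters with absolute value in $[i,j]$ as $w$. So the other arcs have the same heights and labels for $w'$ as for $w$. Now apply the induction hypothesis.
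\end{proof}

\section{Further results}\label{sfurther}

We finish with the consequences announced in the introduction.

\head{Acyclic bundles}

\begin{Corollary}
We have $H^i(\la)=0$ for all $i$ if and only if $\la$ is not alternating.
\end{Corollary}

\begin{proof}
We show that $\cl w\ne0$ for every alternating word $w$, by downward induction on the number of core vertices. If there are $n$ of them, use Lemma~\ref{reorder}. Otherwise, by Corollary~\ref{all} it suffices to find a short arc $c$ with $f_c(w)\ne0$. If some vertex is labelled, join the rightmost one to the next empty vertex on its right. If none is labelled, then either $n_0>0$ or some vertex $x$ has $n_x\ge3$. Take the short half-cup in the first case and the short arc around $x$ in the second.
\end{proof}

\head{Weyl modules and Kempf vanishing}
Let $\la$ be dominant. By Lemma~\ref{zeros}(iii),
\begin{equation}\label{BtoP}
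\Rind_B^Gu(\la)\approx(z(\la))!\,\Rind_{P_\la}^Gu(\la).
\end{equation}

\begin{Corollary}\label{dominant}
Let $\la,\mu$ be dominant with the same core. Then $L(\mu)$ occurs in some $H^i(\la)$ if and only if every cup of $\underline\mu$ has exactly one end labelled in $\la$ and every half-cup has non-negative height. In that case, let $J$ be the set of labelled ends of half-cups. Then
$$
\sum_it^i[R^i\operatorname{ind}_{P_\la}^Gu(\la):L(\mu)]=\prod_{j\in J}\bigl(1+t^{h_\la(j)}\bigr).
$$
In particular, $[H^0(\la):L(\mu)]=2^{\#\{j\in J\,:\,h_\la(j)=0\}}$.
\end{Corollary}

\begin{proof}
Consider the path $p(x)=n_0+\dots+n_x-x$ for $x\ge0$. It starts at $z(\la)$, steps up at labelled vertices, steps down at empty ones, and is level at core vertices. Outside the core, $h_\la(x)=\min(p(x-1),p(x))$.

Suppose the multiplicity is non-zero. All labels are $\vee$, so no cup has two labelled ends. Working outwards from the innermost cups, a cup with one labelled end has height $0$, and a cup with none would have height $-1$. This proves the criterion, and shows that every cup contributes $1$.

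The steps at the ends of half-cups therefore form a non-negative path starting at $z(\la)$. Comparing ranks, its final value is $-2$ times the number of labelled vertices lying on no arc. So it ends at $0$. Consequently, the heights of its down-steps are $0,1,\dots,z(\la)-1$ together with the heights of its up-steps. The former, with $q^{d(\la)}=q^{\binom{z(\la)}2}$, cancel the denominator of $\gamma_{z(\la)}$. An up-step of height $h$ and its partner contribute $q^h(q^h+q^{-h})=1+t^h$. Now use \eqref{BtoP}.
\end{proof}

\begin{Corollary}
For dominant $\la$, we have $R^i\operatorname{ind}_{P_\la}^Gu(\la)=0$ for all $i>0$ if and only if $h_\la(x)\le0$ at every labelled vertex $x$. We have $H^i(\la)=0$ for all $i>0$ if and only if, in addition, $z(\la)\le1$.
\end{Corollary}

\begin{proof}
The condition is sufficient by Corollary~\ref{dominant}. Conversely, let $x$ be labelled with $h_\la(x)>0$, and let $x'>x$ be minimal with $p(x')=0$. Among the vertices $\le x'$ outside the core, join those with $h_\la\ge0$ to the wall. The others form excursions of $p$ below $0$. In these, join each down-step to the next up-step returning to its starting level. To the right of $x'$, join each up-step to the next down-step returning to its starting level. This gives a cup diagram of rank $n$ satisfying the criterion of Corollary~\ref{dominant}, with $x\in J$. So there is higher cohomology. The last statement follows from \eqref{BtoP}.
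\end{proof}

For instance, the trivial module occurs twice in $H^1(2,1,-1,-2)$, although this weight is strictly decreasing.

\head{Partial flag supervarieties}
Let $P\supseteq B$ have Levi factor $Q(k_1)\times\dots\times Q(k_r)$. Let $M$ be an irreducible $P$-module, and write its highest weight $\la$ as a concatenation of dominant weights $\la^{(1)},\dots,\la^{(r)}$.

\begin{Corollary}
Suppose that no $\la^{(j)}$ contains a pair $x,-x$ with $x\neq0$. Then
$$
\sum_it^i[R^i\operatorname{ind}_P^GM:L(\mu)]=\frac{\sum_it^i[H^i(\la):L(\mu)]}{(z(\la^{(1)}))!\cdots(z(\la^{(r)}))!}.
$$
\end{Corollary}

\begin{proof}
By Corollary~\ref{dominant} and \eqref{BtoP}, inducing $u(\la^{(j)})$ to $Q(k_j)$ gives $(z(\la^{(j)}))!\,L(\la^{(j)})$. The outer product of the $u(\la^{(j)})$ and that of the $L(\la^{(j)})$ have the same number of irreducible summands, because their factors have the same endomorphism superalgebras. Now use transitivity of induction.
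\end{proof}

The hypothesis holds whenever each $L(\la^{(j)})$ is a polynomial representation or the dual of one. These give the Schur functors of the tautological bundles and of their duals.

\end{document}
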